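# The strong Arnold chord conjecture for strictly convex domains, and the Lagrangian capacity of the ball

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $n\ge 2$. We prove that every closed Legendrian in the boundary of a smooth strictly convex domain in $\mathbb R^{2n}$ has a Reeb chord that is strictly shorter than every closed Reeb orbit. This proves the strong Arnold chord conjecture for such domains in all dimensions. We also prove that every closed Lagrangian in the ball of capacity $a$ bounds a non-constant $J$-holomorphic disc of area at most $a/2$. This bound is sharp and was conjectured by Cant. Neither theorem assumes anything about non-degeneracy, orientability or the topology of the submanifold.

## 1. Introduction

On $\mathbb C^n=\mathbb R^{2n}$ put $\lambda=\frac12\sum(x_j\,dy_j-y_j\,dx_j)$, $\omega=d\lambda$ and $B(a)=\{\pi|z|^2\le a\}$. Throughout, $n\ge2$. Lagrangian and Legendrian submanifolds are closed, non-empty and embedded.

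### 1.1. Reeb chords

Let $X$ be a compact star-shaped domain with smooth boundary. Write $\operatorname{sys}(X)$ for the least period of a closed Reeb orbit of $\lambda|_{\partial X}$.

Mohnke [Mo] proved that every Legendrian in $\partial X$ has a Reeb chord. Arnold's original conjecture [Ar], now called the *strong* chord conjecture, asks for a chord with distinct endpoints. An example of Hutchings shows that this fails for some star-shaped domains [Ka, §1]. It also fails for a smoothed polydisc, which is convex but not strictly convex [Ca2, §1]. It was known in the following cases:

* the round ball (Ziltener [Zi]);
* uniformly convex domains whose shortest closed orbits have a Morse–Bott component (Kang [Ka]);
* domains in $\mathbb R^4$ that are $C^1$-close to a dynamically convex toric domain (Kang–Zhang [KZ]);
* all uniformly convex domains in $\mathbb R^4$ (Cant [Ca2]).

In higher dimensions there are further results for special classes of Legendrians, such as aspherical ones [CM, Ca2, FL].

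We call a compact convex domain *strictly convex* if its boundary contains no line segment. This is weaker than uniform convexity, since the curvature may vanish.

**Theorem A.** *Let $X\subset\mathbb R^{2n}$, $n\ge2$, be a strictly convex domain with smooth boundary and with $0$ in its interior. Every Legendrian $\Lambda\subset\partial X$ has a Reeb chord of length strictly less than $\operatorname{sys}(X)$. In particular, $\Lambda$ has a chord with distinct endpoints.*

The ratio of the shortest chord to $\operatorname{sys}(X)$ can be arbitrarily close to $1$ for ellipsoids [Ka, §1].

### 1.2. Holomorphic discs

An almost complex structure on $\mathbb C^n$ is *admissible* if it is $\omega$-tame and equals $i$ outside a compact set. For a Lagrangian $L$, let $\hbar(L,J)$ be the least area of a non-constant $J$-holomorphic disc with boundary on $L$. It is finite by [Gr]. Let $A_{\min}(L)\le\hbar(L,J)$ be the infimum of the positive areas of smooth discs with boundary on $L$.

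For an arbitrary $L\subset B(a)$, Chekanov's theorem [Ch] gives $\hbar(L,J)\le a$. Cieliebak and Mohnke [CM] proved $A_{\min}(L)\le a/n$ for tori and raised the question of arbitrary Lagrangians. Faisal and Li [FL] extended their bound to oriented, spin, aspherical Lagrangians. Without a topological hypothesis the value $a/2$ occurs in every dimension.

Cant [Ca1, Conjecture 2] conjectured that $\hbar(L,J)\le a/2$ always holds; see also [FL, §1.2]. The weaker inequality $A_{\min}(L)\le a/2$ was known for $n=2$ and for $L\subset\partial B(a)$ [Ca1, §1.3.3]. We prove the conjecture.

**Theorem B.** *For $n\ge2$, every Lagrangian $L\subset B(a)$ satisfies $\hbar(L,J)\le a/2$ for every admissible $J$.*

**Corollary C.**

1. *The maximum of $A_{\min}(L)$ over all Lagrangians $L\subset B(a)$ is $a/2$.*
2. *If a star-shaped domain $X$ embeds symplectically in $B(a)$, then every Legendrian in $\partial X$ has a Reeb chord of length at most $a/2$.*
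3. *Every Lagrangian in $\mathbb{CP}^{n-1}$ bounds a non-constant holomorphic disc whose area is at most half that of a line.*

*The bounds in (2) and (3) are sharp.*

We do not address Cant's further question of whether $A_{\min}(L)=a/2$ forces $L\subset\partial B(a)$.

### 1.3. Method

We use Gromov's inhomogeneous Cauchy–Riemann equation [Gr] in an energy range where at most one disc can bubble. Fukaya [Fu] described such bubbling by the loop bracket; see also Irie [Ir]. In our range the mod 2 number of bubbles is the value of an explicit cohomology class on the loop space of $L$, and no virtual techniques are needed.

The main observation is that, for $n\ge2$, this class vanishes on loops whose base points lie in a ball of $L$. It also satisfies a Leibniz rule.

For Theorem A we build the inhomogeneous term from a closed Reeb orbit, in the spirit of Clarke's dual action principle [Cl]. We apply it to Mohnke's Lagrangians [Mo], and strict convexity confines the base points to a ball. For Theorem B we use a two-parameter family of annuli with one pole. Its degenerations resemble those in the Cardy relation [Ab].

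## 2. Analytic conventions

All homology and cohomology has coefficients in $\mathbb F_2$. A manifold $M$ may have components of different dimensions, and $\int_M$ is evaluation on the sum of their fundamental classes. We write $\mathbb D$ for the closed unit disc and $S^1=\partial\mathbb D$.

Fix a connected Lagrangian $L$ and an admissible $J$. We consider maps $u:(\Sigma,\partial\Sigma)\to(\mathbb C^n,L)$, where $\Sigma$ is a disc or an annulus, that solve
$$(du-\nu)^{0,1}=0.\tag{1}$$
Here $\nu$ is a $\mathbb C^n$-valued one-form. The $(0,1)$-part refers to a family $(J_z)_{z\in\Sigma}$ of admissible structures, standard outside a fixed ball, with $J_z=J$ near $\partial\Sigma$. The domain and the data may vary in a finite-dimensional family. In §5 the target is enlarged to $\mathbb{CP}^n$.

The *action* of $u$ is
$$\mathcal A(u)=\int_{\partial\Sigma}u^*\lambda .$$
If $\nu=0$ and $u$ maps to $\mathbb C^n$, the action is the area, so it is positive unless $u$ is constant. Constant discs are then regular: the linearized operator has index $n$, and its kernel consists of constants.

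The graph of a solution of (1) is pseudoholomorphic [Gr], so the following standard results apply.

**(F1) Compactness** [Gr, Fr, Liu, MS]. Consider a sequence of solutions with convergent data and symplectic area bounded above. A subsequence has constant homology class and converges to a stable map in that class. Its disc bubbles are $J$-holomorphic. In particular, only finitely many classes occur below a given area, and $\hbar(L,J)$ is positive, attained, and lower semicontinuous in $J$.

**(F2) Simple discs** ([La]; see also [BC, §3]). A non-constant $J$-holomorphic disc decomposes into pieces, each of which covers a simple disc with some positive degree. Its area is the sum of the areas of these simple discs, weighted by the degrees. Hence every non-constant disc of area less than $2\hbar(L,J)$ is simple. After an arbitrarily small perturbation of $J$, all simple discs are regular. We then call $J$ *generic*.

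**(F3) Transversality** [MS, Chapters 3 and 8]. Add a small generic inhomogeneous term on each component of the domain, but not on bubbles. Then the parametrized moduli spaces are regular, and their evaluation maps at distinct points are transverse to any given smooth maps. The term may be supported in small open sets away from the boundary, nodes and marked points, because a non-zero cokernel element cannot vanish on an open set. For the target $\mathbb{CP}^n$ we cut it off near the hyperplane at infinity.

**(F4) Gluing at one node** ([MS, Chapter 10], [BC, §4], [FOOO, §7.1], [Liu]). Suppose that a stratum of curves with one node is a transverse fibre product of regular moduli spaces. Then its neighbourhood in the compactified moduli space is a collar, with the gluing parameter as collar coordinate. For an interior node, our family of domains restricts the complex gluing parameter to a ray.

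We always prove compactness statements for the unperturbed equation. By (F1), the absence of solutions, or of a given degeneration, persists under sufficiently small perturbations. Every moduli space of solutions of (1) that we count is understood to be perturbed as in (F3). When the unperturbed space is compact and has no degenerations, any two small generic perturbations give bordant manifolds. We may therefore choose a convenient perturbation for each computation.

## 3. Counting a single bubble

In this section $L$ is connected, $J$ is generic and $\hbar=\hbar(L,J)$. Let $\mu\in H^n(L)$ be the generator, and let $\Delta\in H^n(L\times L)$ be the class dual to the diagonal.

### 3.1. Two cohomology classes

Let $\mathcal E\subset[\hbar,2\hbar)$ be the finite set of areas less than $2\hbar$ of non-constant $J$-holomorphic discs. For $A\in\mathcal E$, let $\mathcal N_A$ be the space of discs of area $A$ with one boundary marked point, modulo reparametrization. By (F1) and (F2) it is a closed manifold. It has an evaluation map $\mathrm{ev}:\mathcal N_A\to L$.

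Fix a common regular value $p$ of these maps, and put $P_A=\mathrm{ev}^{-1}(p)$. The boundary circles of the discs in $P_A$ form an oriented circle bundle with a section, which is therefore trivial. Evaluation along these circles gives a map
$$h_A:P_A\times S^1\to L,\qquad h_A(P_A\times\{1\})\subset\{p\}.$$
Let $\alpha_A\in H^*(L)$ be Poincaré dual to $\mathrm{ev}_*[\mathcal N_A]$. Let $\beta_A\in H^*(L)$ be Poincaré dual to $Z_A=(h_A)_*[P_A\times S^1]$. These classes need not be homogeneous.

**Lemma 1.** *The class $\beta_A$ has components only in degrees $1,\dots,n-1$, and*
$$(\beta_A\times1)\cup\Delta=\beta_A\times\mu+\mu\times\beta_A.\tag{2}$$

*Proof.* Every component of $P_A\times S^1$ has positive dimension, so $Z_A$ has no component in degree $0$.

The map $h_A$ factors through $(P_A\times S^1)/(P_A\times\{1\})$, which is a reduced suspension. Hence $\langle x\cup y,Z_A\rangle=0$ whenever $x$ and $y$ have positive degree.

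Since $L$ bounds a disc of positive area, $H^1(L;\mathbb R)\neq0$, and so $H^1(L;\mathbb F_2)\ne0$. By Poincaré duality, $\mu$ is a product of classes of degrees $1$ and $n-1\geq1$. Thus $Z_A$ has no component in degree $n$. This proves the first assertion.

For all homogeneous $x,y$ we now have
$$\langle x\cup y,Z_A\rangle=\langle x,Z_A\rangle\int_L\mu\cup y+\langle y,Z_A\rangle\int_L\mu\cup x .$$
This is (2) paired with $x\times y$. ∎

### 3.2. Families of loops

A *family of loops* is a manifold $M$ with a continuous map $x:M\times S^1\to L$. Let $e=x(\cdot,1):M\to L$ be the base point map, and let $\tau_A=x^*\alpha_A/[S^1]\in H^*(M)$ be the slant product. For closed $M$, define elements of $\mathbb F_2$ by
$$\deg M=\int_Me^*\mu,\qquad D_A(M)=\int_M\big(e^*\beta_A+e^*\mu\cup\tau_A\big).\tag{3}$$

Let $Q\subset L$ be a closed embedded $n$-ball, and put $L^\circ=L\setminus Q$. Then
$$H_c^*(L^\circ)=H^*(L,Q)=H^{>0}(L).$$
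By Lemma 1, both $\beta_A$ and $\mu$ belong to this group. So the formula for $D_A(M)$ also makes sense for any family without boundary for which $e$ is a proper map to $L^\circ$. The following properties are immediate.

* **(D1)** If $W$ is a family with boundary and $e:W\to L^\circ$ is proper, then $D_A(\partial W)=0$.
* **(D2)** If $M$ is closed, then $D_A(M)=D_A(e^{-1}(L^\circ))$. In particular, $D_A(M)=0$ if $e(M)\subset Q$.

Reparametrizing the loops while keeping their base points does not change $D_A$.

For closed smooth families $(M,x)$ and $(M',x')$, set
$$M*M'=\{(m,m'):x(m,-1)=x'(m',1)\},$$
and assume that this fibre product is transverse. It is a family of loops: insert $x'(m',\cdot)$ into $x(m,\cdot)$ at the point $-1$.

**Lemma 2.** $D_A(M*M')=D_A(M)\deg M'+\deg M\cdot D_A(M')$.

*Proof.* The map $x(\cdot,-1)$ is homotopic to $e$. So $M*M'$ is dual in $M\times M'$ to $(e\times e')^*\Delta$. Its base point map is $e$. Its loops factor through the pinch map $S^1\to S^1\vee S^1$, so its slant product class is $\tau_A\times1+1\times\tau'_A$. Using (2) and $(\mu\times1)\cup\Delta=\mu\times\mu$, we get
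$$D_A(M*M')=\int_{M\times M'}\Big(e^*\beta_A\times e'^*\mu+e^*\mu\times e'^*\beta_A+(e^*\mu\times e'^*\mu)\cup(\tau_A\times1+1\times\tau'_A)\Big).$$
This is the stated formula. ∎

### 3.3. The bubbling formula

Let $Y$ be a compact manifold with boundary. Consider (1) on $\mathbb D$, with a fixed family $J_z$ and with $\nu=\nu_y$ depending smoothly on $y\in Y$. Let $\mathcal M_c$ be the space of solutions $(y,u)$ with $\mathcal A(u)=c$. The boundary values $u|_{S^1}$ make it a family of loops.

**Proposition 3.** *Suppose that every solution has action greater than $-2\hbar$, and that no solution of negative action has $y\in\partial Y$. Then $\mathcal M_c$ is a closed manifold for $c\le-\hbar$, and the following hold.*

*(a) For every $c<0$, we have $\sum_{A\in\mathcal E}D_A(\mathcal M_{c-A})=0$.*

*(b) Suppose also that $Y=[0,R]$, that $\nu_0=0$, and that there is no solution of action $\le0$ at $y=R$. Then $\sum_{A\in\mathcal E}D_A(\mathcal M_{-A})=1$.*

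*Proof.* There are no sphere bubbles in $\mathbb C^n$. In a limit of solutions of action $c$, the principal component has action greater than $-2\hbar$. The disc bubbles therefore have total area less than $c+2\hbar$.

For $c\le-\hbar$ there are thus no bubbles. For $c\le0$ there is at most one non-constant bubble. If there is one, its area $A$ lies in $\mathcal E$, and the principal component lies in $\mathcal M_{c-A}$, over the interior of $Y$.

Let $c\le0$. Consider the union of all one-dimensional components of
$$\{(y,u)\in\mathcal M_c:u(1)=p\}.$$
It has two kinds of non-compact ends.

(i) The bubble is attached at $1$ and carries the point that maps to $p$. These configurations are the isolated points of the fibre product of $e:\mathcal M_{c-A}\to L$ with $h_A$. Their number mod 2 is $\int_{\mathcal M_{c-A}}e^*\beta_A$.

(ii) The principal component $u$ satisfies $u(1)=p$, and the bubble is attached at some $w\ne1$. These configurations are the isolated points of the fibre product of
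$$e^{-1}(p)\times S^1\to L,\qquad (u,w)\mapsto u(w),$$
with $\mathrm{ev}:\mathcal N_A\to L$. Their number mod 2 is $\int_{\mathcal M_{c-A}}e^*\mu\cup\tau_A$.

The only other possible limit has a constant disc carrying the marked point and joining the principal component to the bubble. It corresponds to the value $1$ of the circle coordinate in (i) or (ii). It has expected dimension $-1$, so it does not occur.

By (F2)–(F4), each configuration in (i) and (ii) is the limit of exactly one end. Hence $\sum_AD_A(\mathcal M_{c-A})$ equals the number of boundary points over $\partial Y$, mod 2. In case (a) there are none. In case (b), with $c=0$, there is exactly one: the constant disc at $p$, with $y=0$. ∎

## 4. Proof of Theorem A

Let $X$ be as in Theorem A, and let $\gamma:\mathbb R/T\mathbb Z\to\partial X$ be a closed Reeb orbit. Put $z_*=\gamma(0)$.

**Proposition 4.** *Let $J$ be admissible. Let $L_k\subset X$ be a sequence of connected Lagrangians such that $L_k\cap N$ is independent of $k$ for some neighbourhood $N$ of $z_*$ in $\mathbb C^n$. Then $\sup_k\hbar(L_k,J)<T$.*

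For a constant sequence, this says that $\hbar(L,J)<\operatorname{sys}(X)$ for every Lagrangian $L\subset X$.

*Proof.* Suppose not. After re-indexing, with repetitions allowed, we can choose $J_k\to J$ generic for $L_k$ such that
$$\hbar_k:=\hbar(L_k,J_k)\ge T-\varepsilon_k>T/2,\qquad\varepsilon_k\to0.$$

**Step 1: an energy identity.** Parametrize $S^1$ by $t\mapsto e^{2\pi it/T}$. Extend the reversed orbit $t\mapsto\gamma(-t)$ to a smooth map $\Gamma:\mathbb D\to\mathbb C^n$. For $r\in[0,3]$ consider
$$(du-r\,d\Gamma)^{0,1}=0,\qquad u(S^1)\subset L_k,\tag{4}$$
with $J_z\equiv J_k$. Put $f=u-r\Gamma$. Then $df$ is complex linear with respect to $J_k(u)$. Hence
$$\int_{\mathbb D} f^*\omega\ge c_0\|df\|_{L^2}^2,$$
with $c_0>0$ independent of $k$.

The linear function $z\mapsto\omega(z,\dot\gamma(t))$ vanishes on $T_{\gamma(t)}\partial X$ and equals $2$ at $\gamma(t)$. By strict convexity, the function
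$$\ell(t,z)=2-\omega(z,\dot\gamma(-t)),\qquad z\in X,$$
is non-negative and vanishes only at $z=\gamma(-t)$.

Let $x(t)$ be the boundary loop of $u$. Stokes' theorem and integration by parts give
$$\int_{\mathbb D}f^*\omega=\mathcal A(u)+r\int_0^T\omega\big(x(t),\dot\gamma(-t)\big)\,dt-r^2T .$$
Equivalently,
$$\int_{\mathbb D}f^*\omega+T(1-r)^2+r\int_0^T\ell(t,x(t))\,dt=\mathcal A(u)+T.\tag{5}$$

All three terms on the left are non-negative. So every solution has action at least $-T>-2\hbar_k$, and there is no solution of action $\le0$ at $r=3$. Proposition 3(b) applies and gives, for each $k$,
$$\sum_{A\in\mathcal E}D_A(\mathcal M_{-A})=1.\tag{6}$$

**Step 2: the base points converge.** We claim that if $(r_k,u_k)$ solve (4) with $\mathcal A(u_k)\le-\hbar_k$, along any subsequence of indices, then $u_k(1)\to z_*$.

The right side of (5) is at most $\varepsilon_k$. Therefore
$$r_k\to1,\qquad \|df_k\|_{L^2}\to0,\qquad \int_0^T\ell(t,x_k(t))\,dt\to0.$$
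By compactness, $\ell$ has a positive lower bound outside any neighbourhood of its zero set. So $x_k(t)\to\gamma(-t)$ in measure. Since $X$ is bounded, the convergence also holds in $L^2$. Thus $f_k|_{S^1}\to0$ in $L^2$, and the Poincaré inequality gives
$$u_k\to\Gamma\quad\text{in }W^{1,2}(\mathbb D).\tag{7}$$

Suppose the claim fails. Pass to a subsequence with $|u_k(1)-z_*|>\eta$, where $\eta>0$ is so small that the closed ball of radius $2\eta$ about $z_*$ lies in $N$.

Fix a small $\epsilon>0$. By (7) and Fubini's theorem, there are radii $\epsilon_k\in(\epsilon,2\epsilon)$ such that $u_k-\Gamma$ tends to zero in $W^{1,2}$, and hence uniformly, on the arcs $\mathbb D\cap\{|z-1|=\epsilon_k\}$. For $\epsilon$ small and $k$ large, $u_k$ maps this arc to within $\eta/4$ of $z_*$.

Let $\Omega_k=\mathbb D\cap\{|z-1|\le\epsilon_k\}$. By continuity, some $w_k\in S^1\cap\Omega_k$ satisfies $|u_k(w_k)-z_*|=\eta$.

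The graph of $u_k|_{\Omega_k}$ is pseudoholomorphic, for almost complex structures that converge smoothly as $k\to\infty$. Inside the ball of radius $\eta/2$ about $(w_k,u_k(w_k))$, its boundary lies on $S^1\times(L_k\cap N)$. This totally real submanifold does not depend on $k$. The monotonicity lemma at boundary points [Si, §4.7] therefore bounds the area of the graph from below by a positive constant independent of $k$ and $\epsilon$.

On the other hand, by (7) this area is at most
$$\int_{\Omega_k}(1+|du_k|^2)\le C\epsilon^2+o(1)\qquad(k\to\infty),$$
where $C$ depends only on $\Gamma$. For small $\epsilon$ this is a contradiction, and the claim follows.

**Step 3.** Take $k$ large. By Step 2, and because $L_k\cap N$ is fixed, the base points of all solutions of action $\le-\hbar_k$ lie in the interior of a ball $Q\subset L_k$. (If $z_*\notin L_k$, there are no such solutions.) The same holds after a small perturbation. By (D2), $D_A(\mathcal M_{-A})=0$ for every $A\in\mathcal E$. This contradicts (6). ∎

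**Proof of Theorem A.** We may assume that $\Lambda$ is connected. Let $\varphi_t$ be the Reeb flow, and let $\gamma$ have period $T=\operatorname{sys}(X)$. Suppose that $\Lambda$ has no chord of length less than $T$.

Following Mohnke [Mo], put $\Psi(y,t,\sigma)=\sqrt\sigma\,\varphi_t(y)$. This is an injective immersion
$$\Psi:\Lambda\times(0,T)\times(0,1]\to X,\qquad \Psi^*\lambda=\sigma\,dt.$$
Let $C_k$ be the boundary of $[1/k,T-1/k]\times[1/k,1]$, with its corners rounded within distance $1/k$. It encloses an area $A_k\to T$. Then $L_k=\Psi(\Lambda\times C_k)$ is a connected Lagrangian in $X$, and the periods of $\lambda$ on $L_k$ lie in $A_k\mathbb Z$. Hence $\hbar(L_k,i)\ge A_k$.

The orbit $\gamma$ is nowhere tangent to the Legendrians $\Lambda$ and $\varphi_T(\Lambda)$, so it meets them only finitely often. Shift its parameter so that $z_*=\gamma(0)$ lies on neither. Then $z_*$ is not in the compact set
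$$K=\Psi(\Lambda\times\{0,T\}\times[0,1]),$$
which contains the origin. Outside any given neighbourhood of $K$, the Lagrangian $L_k$ agrees with $\Psi(\Lambda\times[0,T]\times\{1\})$ for all large $k$. So Proposition 4 applies to a tail of the sequence, and it contradicts $A_k\to T$. ∎

## 5. Proof of Theorem B

Suppose that $L\subset B(a)$ and $\hbar=\hbar(L,J)>a/2$. Passing to a component and perturbing $J$, we may assume that $L$ is connected and $J$ is generic.

Choose a smooth path of admissible structures $J^t$, standard outside a fixed ball, with $J^0=J$ and $J^1=i$. Choose $C$ such that $|\xi|^2\le C\,\omega(\xi,J^t\xi)$ for all $t$ and all tangent vectors $\xi$. Fix $\delta>0$ so small that
$$\kappa:=C\delta<1,\qquad \frac a{1-\kappa}<2\hbar .$$

Fix a ball $Q\subset L$ and a point $q$ in its interior, and put $L^\circ=L\setminus Q$. Since $n<2n-1$, Sard's theorem gives a unit vector $v_0$ with
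$$q+tv_0\notin L\quad\text{for all }t>0.\tag{8}$$

### 5.1. An action bound for curves with one pole

**Lemma 5.** *Let $\Sigma$ be a disc or an annulus, and let $z_0$ be an interior point. Let $G$ be the Green function, so that $G|_{\partial\Sigma}=0$ and $G\sim-\log|z-z_0|$ near $z_0$. Let $\phi:\Sigma\to[0,1]$ be smooth and equal to $1$ on $\{G\ge\delta\}$.*

*Suppose that $u:(\Sigma\setminus\{z_0\},\partial\Sigma)\to(\mathbb C^n,L)$ is $J^{\phi(z)}$-holomorphic, with at most a simple pole at $z_0$. Then*
$$\mathcal A(u)\ge-\frac a{1-\kappa}>-2\hbar .$$
*If $(\Sigma,z_0)=(\mathbb D,0)$ and $\mathcal A(u)\le0$, then the residue of $u$ is bounded in terms of $a$ and $\kappa$.*

*Proof.* Let $\theta$ be a local harmonic conjugate of $G$. The measure $|d\theta|$ has mass $2\pi$ on each level of $G$, and it is preserved along gradient lines. Choose a regular value $g\in(\delta,2\delta)$ of $G$, and put
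$$m=\frac12\int_{G=g}|u|^2\,|d\theta|,\qquad E=\int_{G\le g}u^*\omega .$$

On $\{G\ge g\}$, the function $e^{-2G}|u|^2$ is locally the squared norm of a holomorphic map, also at $z_0$. So it is subharmonic, and the integral of its outward normal derivative over $\{G=g\}$ is non-negative. Along this curve, oriented as the boundary of $\{G\geq g\}$, we have
$$u^*\lambda=\tfrac14\,\partial_{\mathbf n}|u|^2\,ds,\qquad -\partial_{\mathbf n}G\,ds=|d\theta|.$$
It follows that $\int_{G=g}u^*\lambda\ge-m$. By Stokes' theorem,
$$\mathcal A(u)\ge E-m.\tag{9}$$

Apart from finitely many gradient lines, the region $\{G\le g\}$ is swept out by gradient lines from $\partial\Sigma$ to $\{G=g\}$. There $(G,\theta)$ are conformal coordinates, so
$$\iint_{G\le g}|\partial_Gu|^2\,dG\,|d\theta|\le CE.$$
Since $L\subset B(a)$, we also have $\frac12\int_{\partial\Sigma}|u|^2|d\theta|\le a$. Integrating along gradient lines and using the Minkowski and Cauchy–Schwarz inequalities gives
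$$\sqrt m\le\sqrt a+\sqrt{gCE/2}\le\sqrt a+\sqrt{\kappa E}.\tag{10}$$
By Cauchy–Schwarz again, $m\le a/(1-\kappa)+E$. With (9), this proves the action bound.

If $\mathcal A(u)\le0$, then $E\le m$ by (9), and (10) gives $\sqrt m\le\sqrt a/(1-\sqrt\kappa)$. On the disc, Cauchy's formula on $|z|=e^{-g}$ now bounds the residue. ∎

### 5.2. Discs with one pole

Fix a smooth function $\chi:\mathbb D\to[0,1]$ that equals $1$ near $\{|z|\le e^{-\delta}\}$ and $0$ near $\{|z|\ge e^{-\delta/2}\}$.

For $c<0$, let $\mathcal S_c$ be the space of $J^{\chi(z)}$-holomorphic maps $(\mathbb D\setminus\{0\},S^1)\to(\mathbb C^n,L)$ of action $c$ with at most a simple pole at $0$. The residue is non-zero, because $c<0$. Let $\mathcal R_c\subset\mathcal S_c$ consist of the maps whose residue is a positive multiple of $v_0$.

These spaces are of the type considered in §3.3. Let $\psi$ be a cut-off function supported in $\{|z|<e^{-\delta}\}$ and equal to $1$ near $0$. A map $u$ with residue $v$ corresponds to the smooth solution $u-\psi v/z$ of (1) with
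$$\nu_v=-v\,\bar\partial\psi/z.$$
The two maps have the same boundary loop.

By Lemma 5, Proposition 3(a) applies with $Y$ a large ball of residues. Likewise Proposition 3(b) applies with $Y=\{tv_0:0\le t\le R\}$ for large $R$. Thus $\mathcal S_c$ and $\mathcal R_c$ are closed manifolds for $c\le-\hbar$, and
$$\sum_{A\in\mathcal E}D_A(\mathcal S_{-A-c})=0\quad\text{for all }c>0,\qquad\qquad\sum_{A\in\mathcal E}D_A(\mathcal R_{-A})=1.\tag{11}$$
We will use annuli to show that these identities contradict each other.

### 5.3. A pentagon of annuli

For $(\rho_1,\rho_2)\in(0,1)^2$, let
$$\Sigma=\{(\xi_1,\xi_2)\in\mathbb D^2:\xi_1\xi_2=\rho_1\rho_2\}.$$
Its boundary circles are $\partial_j=\{|\xi_j|=1\}$, for $j=1,2$. Mark the boundary points $w_j=\{\xi_j=1\}$ and the interior point $z_0=(-\rho_1,-\rho_2)$. The holomorphic functions
$$\zeta_j=\frac{\xi_j+\rho_j}{1+\rho_j\xi_j}:\Sigma\to\mathbb D$$
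satisfy $\zeta_j(z_0)=0$, $\zeta_j(w_j)=1$, and $|\zeta_j|=1$ on $\partial_j$.

The Deligne–Mumford compactification of this family is a pentagon, obtained from $[0,1]^2$ by blowing up the corner $(1,1)$. The functions $\zeta_j$ extend to the nodal fibres. Over the five open sides the fibres are as follows.

* **Side I** ($\rho_2=0$). There are two discs, with coordinates $\zeta_1$ and $\zeta_2$. An interior node joins $\zeta_1=\rho_1$ to $\zeta_2=0$. The first disc contains $z_0$ and $w_1$, and the second contains $w_2$.
* **Side II** ($\rho_1=0$). The same holds with the indices exchanged.
* **Side III** ($\rho_1=1$). The annulus $\{\xi_1\xi_2=\rho_2\}$ contains $w_1$ and $w_2$. A disc with coordinate $\zeta_1$ contains $z_0$, and its point $\zeta_1=1$ is attached to the annulus at $\xi_1=-1$. On the annulus $\zeta_1\equiv1$, and on the disc $\zeta_2\equiv0$.
* **Side IV** ($\rho_2=1$). The same holds with the indices exchanged.
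* **Side V** ($\rho_1,\rho_2\to1$). Two discs are joined at two boundary nodes. One contains $z_0$. The other contains $w_1$ and $w_2$, and on it $\zeta_1\equiv\zeta_2\equiv1$.

We need two facts about the corners and side V.

* **(C1)** At the corner $(0,0)$, the point $z_0$ lies on a sphere.
* **(C2)** Over the closed side V and at the corners $(1,0)$ and $(0,1)$, the points $w_1$ and $w_2$ lie on one disc, or on two discs joined by an interior node. These discs do not contain $z_0$, and on each of them one of the $\zeta_j$ is identically $1$.

Choose a smooth family of functions $\chi_\rho:\mathbb D\to[0,1]$, for $\rho\in[0,1]$, such that:

* $\chi_\rho=1$ on $\{|z|\le e^{-\delta}\}$ and $\chi_\rho=0$ on $\{|z|\ge e^{-\delta/2}\}$;
* $\chi_\rho$ is constant near the point $z=\rho$;
* $\chi_\rho=\chi$ for $\rho$ near $0$ and near $1$.

For example, precompose $\chi$ with a map that collapses a very small disc around $\rho$. On every fibre put
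$$\phi=\chi_{\rho_1}(\zeta_1)\,\chi_{\rho_2}(\zeta_2),\qquad J_z=J^{\phi(z)}.$$
Then $J_z=J$ near the boundary and near the boundary nodes. Near the interior nodes, $J_z$ is independent of $z$.

If the component containing $z_0$ has boundary, the maximum principle gives $|\zeta_j|\le e^{-G}$ on it. So $\phi=1$ on $\{G\ge\delta\}$, and Lemma 5 applies to that component.

For $A\in\mathcal E$, let $\mathcal W_A$ be the space of triples $(\rho_1,\rho_2,u)$, where $u:(\Sigma\setminus\{z_0\},\partial\Sigma)\to(\mathbb C^n,L)$ is $J_z$-holomorphic with a simple pole at $z_0$, and
$$\mathcal A(u)=-A,\qquad u(w_2)=q,\qquad u(w_1)\in L^\circ .$$

Regard $u$ as a map to $\mathbb{CP}^n=\mathbb C^n\cup H$, with $u(z_0)\in H$ and intersection number $u\cdot H=1$. Choose a Kähler form on $\mathbb{CP}^n$ that equals $\omega$ on a sufficiently large ball. It tames all the $J_z$. The area of $u$ is $\mathcal A(u)$ plus the area of a line, so (F1) applies.

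**Lemma 6.** *A Gromov limit of elements of $\mathcal W_A$ has no bubbles. Its domain lies over the interior of the pentagon or over one of the open sides I–IV.*

*Proof.* The limit satisfies $u(w_1)\ne q$, since $q$ is interior to $Q$.

No component maps into $H$. Indeed, consider a maximal connected union of such components. It is a tree of spheres. Each node joining it to the rest of the curve contributes at least $1$ to $u\cdot H$, and so does each non-constant sphere in it. The tree would therefore be constant, with one attaching node and at most one marked point. This contradicts stability.

By positivity of intersections, the component containing $z_0$ has a simple pole there and no other pole. All other components map to $\mathbb C^n$, so they have non-negative action.

The total action is negative, so the component containing $z_0$ is not a sphere. By (C1), this excludes the corner $(0,0)$. By Lemma 5, the other components have total area less than
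$$2\hbar-A\le\hbar.\tag{12}$$
Hence every $J$-holomorphic disc among them is constant, and so is every sphere. Thus there are no bubbles.

Finally, the discs in (C2) have $J_z\equiv J$, so they would be constant. This would give $u(w_1)=u(w_2)=q$, which is false. ∎

Let $\overline{\mathcal W}_A$ be $\mathcal W_A$ together with the nodal solutions over sides I–IV that satisfy the same constraints. By Lemma 6, (F3) and (F4), it is a manifold with boundary, and
$$e(u)=u(w_1)$$
defines a proper map $\overline{\mathcal W}_A\to L^\circ$.

Make $\overline{\mathcal W}_A$ a family of loops by restricting $u$ to $\partial_1$. Parametrize $\partial_1$ starting at $w_1$, proportionally to the measure $d\arg\xi_1+d\arg\zeta_1$. This parametrization extends continuously over all four sides. Over side III it also runs around the attached disc.

Denote the four parts of the boundary by $\mathrm I_A$, $\mathrm{II}_A$, $\mathrm{III}_A$ and $\mathrm{IV}_A$. By (D1),
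$$D_A(\mathrm I_A)+D_A(\mathrm{II}_A)+D_A(\mathrm{III}_A)+D_A(\mathrm{IV}_A)=0.\tag{13}$$

### 5.4. Sides I and II

**Lemma 7.** $D_A(\mathrm I_A)=D_A(\mathcal R_{-A})$ *and* $D_A(\mathrm{II}_A)=0$.

*Proof.* Over either side, a solution consists of a parameter $\rho\in(0,1)$, a disc $u$ with a pole at $0$, and a disc $u'$ without a pole, such that $u(\rho)=u'(0)$. The function $\phi$ equals $\chi_\rho$ on the first disc and $\chi_\rho(\rho)\,\chi$ on the second.

Deform these two functions linearly to $\chi$ and to $0$, respectively. They need not agree at the node, since we are only deforming a fibre product. Lemma 5 applies throughout the deformation, and nothing changes for $\rho$ near $1$. So the proof of Lemma 6 applies throughout as well, and the deformation gives a bordism that is proper over $L^\circ$.

At the end of the deformation, $u'$ is $J$-holomorphic. By (12) it is constant. Constant discs are regular, so we leave the equation for $u'$ unperturbed there. We may therefore replace the two sides by
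$$\mathrm I'=\{(\rho,u)\in(0,1)\times\mathcal S_{-A}:\ u(\rho)=q,\ u(1)\in L^\circ\},$$
$$\mathrm{II}'=\{(\rho,u,y)\in(0,1)\times\mathcal S_{-A}\times L^\circ:\ u(\rho)=y,\ u(1)=q\}.$$
The loop of an element of $\mathrm I'$ is $u|_{S^1}$. The loop of an element of $\mathrm{II}'$ is the constant loop at $y$.

The function $(\rho,u)\mapsto\rho\,u(\rho)$ is smooth on the compact manifold $[0,1]\times\mathcal S_{-A}$. At $\rho=0$ it equals the non-zero residue of $u$.

For $\mathrm I'$, consider
$$\{(\rho,t,u)\in[0,1]\times[0,\infty)\times\mathcal S_{-A}:\ \rho\,(u(\rho)-q)=tv_0,\ \ u(1)\in L^\circ\}.$$
Here $t$ is bounded, so this space is proper over $L^\circ$. By (8) it has no point with $\rho=1$, and it has no point with $\rho=t=0$. For generic data it is a manifold with boundary. Its boundary at $t=0$ is $\mathrm I'$. Its boundary at $\rho=0$ is the part of $\mathcal R_{-A}$ over $L^\circ$. The first assertion follows from (D1) and (D2).

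For $\mathrm{II}'$, consider in the same way
$$\{(\rho,t,u,y):\ \rho\,(u(\rho)-y)=-tv_0,\ \ u(1)=q,\ \ y\in L^\circ\},$$
with the constant loop at $y$. Again (8) excludes $\rho=1$. This is a proper bordism from $\mathrm{II}'$ to $F\times L^\circ$, where $F$ is the closed manifold of all $u\in\mathcal S_{-A}$ with $u(1)=q$ and with residue a negative multiple of $v_0$.

The class $\tau_A$ vanishes on a family of constant loops. So $D_A(F\times L^\circ)$ is a multiple of $\int_L\beta_A$. This is zero by Lemma 1. ∎

### 5.5. Sides III and IV

For $0<c<\hbar$, let $\Theta_c$ be the space of pairs $(\rho,u)$, where $\rho\in(0,1)$ and
$$u:\{\xi_1\xi_2=\rho\}\to\mathbb C^n$$
is a $J$-holomorphic annulus with boundary on $L$, of area $c$, with $u(w_2)=q$. Its loop is $u|_{\partial_1}$.

The space $\Theta_c$ is compact. There are no bubbles, because $c<\hbar$. A limit with $\rho\to0$ or $\rho\to1$ would consist of $J$-holomorphic discs of area less than $\hbar$. These would all be constant, contradicting $c>0$. So $\Theta_c$ gives a closed family of loops. By (F1), it is non-empty for only finitely many $c$.

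**Lemma 8.** $\displaystyle D_A(\mathrm{III}_A)+D_A(\mathrm{IV}_A)=\sum_{0<c<\hbar}\deg\Theta_c\cdot D_A(\mathcal S_{-A-c}).$

*Proof.* Over sides III and IV we have $\phi=0$ on the annulus and $\phi=\chi$ on the disc. The annulus is non-constant, since $u(w_1)\ne q=u(w_2)$. Its area $c$ is less than $\hbar$ by (12). So the annulus belongs to $\Theta_c$, and the disc belongs to $\mathcal S_{-A-c}$.

Thus $\mathrm{III}_A$ is the part over $L^\circ$ of $\bigsqcup_c\Theta_c*\mathcal S_{-A-c}$. By (D2) and Lemma 2,
$$D_A(\mathrm{III}_A)=\sum_c\Big(D_A(\Theta_c)\deg\mathcal S_{-A-c}+\deg\Theta_c\cdot D_A(\mathcal S_{-A-c})\Big).$$

Over side IV, the disc is attached at the point $\xi_2=-1$ of $\partial_2$, and the loop is that of the annulus alone. Sliding this point along $\partial_2$ to $w_2$ shows that its evaluation map $\Theta_c\to L$ is homotopic to the constant map $q$. So the fibre product is dual in $\Theta_c\times\mathcal S_{-A-c}$ to $1\times e^*\mu$. Using (D2) again,
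$$D_A(\mathrm{IV}_A)=\sum_cD_A(\Theta_c)\deg\mathcal S_{-A-c}.$$
Adding the two formulas mod 2 proves the lemma. ∎

### 5.6. Conclusion

By (13) and Lemmas 7 and 8, every $A\in\mathcal E$ satisfies
$$D_A(\mathcal R_{-A})=\sum_{0<c<\hbar}\deg\Theta_c\cdot D_A(\mathcal S_{-A-c}).$$
Sum over $A$. By (11), the left side gives $1$ and the right side gives $0$. This contradiction proves Theorem B. ∎

## 6. Proof of Corollary C

(1) The upper bound follows from Theorem B. For the lower bound, take the classical Lagrangian
$$\{e^{i\theta}x:\ \theta\in\mathbb R,\ x\in\mathbb R^n\cap\partial B(a)\}.$$
On it $\lambda=\frac a{2\pi}\,d\theta$, and $\theta$ is well defined modulo $\pi$. So $A_{\min}=a/2$.

(2) Suppose that a connected Legendrian in $\partial X$ has no chord of length at most $a/2$. By compactness, it has no chord of length less than $T$, for some $T>a/2$. Mohnke's construction in §4 gives a Lagrangian in $X$ whose periods lie in $A\mathbb Z$, for some $A>a/2$. Since $X$ is simply connected, the image of this Lagrangian in $B(a)$ has the same periods. This contradicts Theorem B. The bound is attained by $\mathbb R^n\cap\partial B(a)$.

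(3) Normalize lines to have area $1$. The preimage of the given Lagrangian under the Hopf map is a Lagrangian in $\partial B(1)$. By Theorem B it bounds a non-constant holomorphic disc $u$ of area at most $1/2$. The projection of $u$ to $\mathbb{CP}^{n-1}$ extends holomorphically across the zeros of $u$. By Stokes' theorem, the area of $u$ equals the area of its projection plus the number of zeros. Hence $u$ has no zeros, and its projection has the same positive area. The bound is attained by $\mathbb{RP}^{n-1}$. ∎
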